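# Exact Confidence Bands without Removing the Bias

Claude

*Autonomous unpublished manuscript*

**Abstract.** Confidence bands for a density are usually calibrated by making the smoothing bias negligible, either by undersmoothing or by a correction that needs extra smoothness. We show that this is unnecessary. For a kernel density estimator with bandwidth $h$ in dimension $d$, the distribution of the $L_\infty$ error, bias included, can be estimated at a polynomial rate, uniformly over a Hölder ball of smoothness $s\ge2$, when $nh^{2s+d}\le c\log n$. This range is sharp up to the constant: no consistent estimator exists when $nh^{2s+d}\ge C\log n$. In particular, the ordinary estimator with a conventional bandwidth has an asymptotically exact band when only bounded second derivatives are assumed. On that class, bootstrapping the debiased estimator has worst-case coverage tending to zero. For $d=1$, under a condition on the kernel, we show that the minimax rate of calibration at the MSE-optimal bandwidth is $n^{-(s-1)/(2s+1)^2+o(1)}$.

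## 1 Introduction

A confidence band around a kernel density estimator (KDE) $\hat p_h$ requires a quantile of $\|\hat p_h-p\|_\infty$. The bootstrap reproduces the stochastic part of this error but not its bias. At a bandwidth that minimizes the mean squared error (MSE), the two parts have the same order.

The usual remedy is to make the bias negligible. One may undersmooth, at the price of a wider band and a bandwidth that standard selectors do not supply. Or one may debias. Cheng and Chen (2019), building on Calonico, Cattaneo and Farrell (2018), bootstrap a debiased KDE at the conventional bandwidth $h\asymp n^{-1/(d+4)}$. They assume smoothness $2+\delta_0$ with $\delta_0>2/3$, which makes that bandwidth undersmooth the debiased estimator. If $p$ has no smoothness to spare, the problem returns, because the bias at a point cannot be estimated accurately enough.

In this paper we show that a simultaneous band does not need the bias at any particular point. As an illustration, take $N$ independent standard normals $Z_j$ and bounded biases $b_j$. For large $t$,

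$$P\Big(\max_j|Z_j+b_j|\le t\Big)\approx\exp\Big\{-2\bar\Phi(t)\sum_j\cosh(tb_j)e^{-b_j^2/2}\Big\}.$$

The biases enter only through a sum of $N$ smooth terms. Such a sum can be estimated even when none of its terms can.

For the KDE, the bias has components at all scales below $h$, and the noise in estimating them grows geometrically. The obvious unbiased estimator of the sum then has an enormous variance. We control it by truncating a Taylor expansion according to a degree that charges more for finer scales.

*Main Contributions.*

- We estimate the law of the $L_\infty$ error, bias included, at a polynomial rate for bandwidths up to a small multiple of $h_*=(\log n/n)^{1/(2s+d)}$ (Theorem 2).
- We obtain honest, asymptotically exact bands around the ordinary KDE, also for data-driven bandwidths (Theorems 3 and 4).
- We prove that this is impossible above a large multiple of $h_*$. At the MSE-optimal bandwidth, the pointwise analogue is impossible and the usual bootstrap fails (Theorem 5).
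- We determine the minimax exponent of calibration in dimension one (Theorem 6).

*Related Work.* The exact bands of Bickel and Rosenblatt (1973), Giné and Nickl (2010) and Bull (2012) undersmooth. The bootstrap theory of Chernozhukov, Chetverikov and Kato (2014) gives exact coverage when $nh^{2s+d}\log n\to0$. Robust bias correction and prepivoting (Cavaliere et al., 2025) assume more smoothness than the bandwidth is tuned to. Bias-aware methods (Armstrong and Kolesár, 2020) guard against the worst bias and are otherwise conservative. Hall and Horowitz (2013) give up coverage at a fraction of the points. Estimating the loss is a classical route to $L_2$ confidence balls (Li, 1989; Robins and van der Vaart, 2006). We know of no earlier result that estimates the law of the $L_\infty$ loss uniformly when the bias is not negligible.

Several of our tools are borrowed. The Euler characteristic approximation and the residual field in Lemma 8 come from Taylor, Takemura and Adler (2005), and Cheng (2016) treats a nonzero mean. Unbiased estimation of approximating polynomials and moment-matching priors go back to Lepski, Nemirovski and Spokoiny (1999). Multiresolution U-statistics appear in Kerkyacharian and Picard (1996). The bump constructions for Theorem 5(a,b) are standard; see Low (1997).

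*Outline.* Section 2 defines the estimator and Section 3 the band. Section 4 states the results, and Section 5 discusses their limits. The proofs are in the appendices.

## 2 Estimator of the Error Distribution

### 2.1 Kernel Density Estimator

Let $X_1,\dots,X_n$ be IID with density $p$ on $\mathbb R^d$, and let $\mathbb D=[0,1]^d$. Write $K_h=h^{-d}K(\cdot/h)$, $\hat p_h=n^{-1}\sum_iK_h(\cdot-X_i)$ and $p_h=K_h*p$. With $\|\cdot\|_{\mathbb D}$ the supremum norm on $\mathbb D$, our target is

$$F_p(t)=P\big(\sqrt{nh^d}\,\|\hat p_h-p\|_{\mathbb D}\le t\big).$$

We use the coordinate $y=x/h\in T=[0,1/h]^d$ and set

$$b(y)=\sqrt{nh^d}\,(p_h-p)(hy),\qquad \sigma^2(y)=\|K\|_2^2\,p_h(hy).$$

Let $\mathcal Df=(f,\nabla f,\nabla^2f)\in\mathbb R^q$, where $q=(d+1)(d+2)/2$. We split the bias into scales $m=1,\dots,M$:

$$\chi_m(y,x)=\sqrt{nh^d}\;\mathcal D_y\big[(K_{2^{1-m}h}-K_{2^{-m}h})(hy-x)\big],\qquad \xi_m(y)=E\chi_m(y,X_1).$$

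Then $\xi:=\sum_{m\le M}\xi_m=\mathcal D\bar b$, where $\bar b(y)=\sqrt{nh^d}(p_h-p_{2^{-M}h})(hy)$.

### 2.2 Exceedance Intensity

Let $W$ be the stationary Gaussian field obtained by convolving white noise with $K/\|K\|_2$. Let $r$ be its covariance function and $\Gamma=-\nabla^2r(0)$. Write $\phi$ and $\bar\Phi$ for the standard normal density and tail, and $\varphi$ for the $N(0,\Gamma)$ density. Define

$$\psi(a,v,H)=\varphi(v)\,E\big[\det(H-\nabla^2W(0))\,1\{W(0)>a\}\big].$$

The matrix $\nabla^2W(0)+W(0)\Gamma$ is independent of $W(0)$. Hence

$$\psi(a,v,H)=\varphi(v)\phi(a)\int_0^\infty\Pi(a+w,H)\,e^{-aw-w^2/2}\,dw,\tag{1}$$

where $\Pi(w,H)$ is a polynomial of total degree $d$ whose $w^d$ coefficient is $\det\Gamma$. In particular, $\psi$ is a known entire function. With $e_0=(1,0,\dots,0)$, put

$$\Psi_{t,\sigma}(\zeta)=\psi\Big(\frac{te_0-\zeta}{\sigma}\Big)+\psi\Big(\frac{te_0+\zeta}{\sigma}\Big)=\sum_{\gamma\in\mathbb N_0^q}c_\gamma(t,\sigma)\zeta^\gamma .$$

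The *exceedance intensity* is $\Lambda(t)=\int_T\Psi_{t,\sigma(y)}(\xi(y))\,dy$. Lemma 1 shows that $F_p\approx e^{-\Lambda}$.

### 2.3 Multiscale U-statistics

Fix an integer $J$. Write $\zeta^\gamma=\zeta_{j_1}\cdots\zeta_{j_k}$ with $k=|\gamma|$, and let $(n)_k=n!/(n-k)!$. Set $U_0=1$ and

$$U_\gamma(y)=\sum_{\substack{1\le m_1,\dots,m_k\le M\\ m_1+\dots+m_k\le J}}\ \frac1{(n)_k}\sum_{i_1,\dots,i_k\text{ distinct}}\ \prod_{l=1}^k\chi_{m_l,j_l}(y,X_{i_l}).$$

Thus a factor from scale $m$ uses $m$ units of the budget $J$. With $\hat\sigma^2(y)=\|K\|_2^2\max\{\hat p_h(hy),1/n\}$, define

$$\hat\Lambda(t)=\sum_{|\gamma|\le J}\int_Tc_\gamma(t,\hat\sigma(y))\,U_\gamma(y)\,dy,\qquad \hat F(t)=\inf_{t'\ge t}e^{-\hat\Lambda(t')}.\tag{2}$$

The function $\hat F$ is continuous and nondecreasing, and it tends to one.

*Remark 1.* The $U_\gamma(y)$ can be read off from the coefficients of $\prod_i\{1+\sum_mz^m\,w^\top\chi_m(y,X_i)\}$, truncated at degree $J$ in $z$. Since $J=O(\log n)$, computing them takes time polynomial in $n$.

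## 3 Confidence Bands

> **Confidence Band of the Density Function**
>
> 1. Choose $h$ by a standard selector, and round it as in (3).
> 2. Take $M=\lceil\frac12\log_2\log n\rceil$ and $J=\lceil(\log n)^{3/4}\rceil$.
> 3. Compute $\hat F$ by (2), and let $\hat t_{1-\alpha}=\inf\{t\ge0:\hat F(t)\ge1-\alpha\}$.
> 4. Output $\hat C_{1-\alpha}(x)=\big[\hat p_h(x)\pm\hat t_{1-\alpha}/\sqrt{nh^d}\,\big]$.

Steps 2–4 use neither the smoothness of $p$ nor a bound on its derivatives. To round a selected bandwidth $\hat h$, fix any $\varepsilon>0$, draw an independent $V\sim\mathrm{Unif}[0,1]$, and use

$$\tilde h=\exp\big\{\varepsilon\big(\lfloor\varepsilon^{-1}\log\hat h+V\rfloor-V\big)\big\}\in[e^{-\varepsilon}\hat h,\hat h].\tag{3}$$

A deterministic bandwidth needs no rounding.

## 4 Theoretical Analysis

### 4.1 Validity of the Calibration

Fix $s>1$ and $L>0$.

**Assumptions.**

- **(K)** $K$ is $C^4$ and supported in $[-\frac12,\frac12]^d$, with $\int K=1$ and $\int x^\gamma K(x)dx=0$ for $0<|\gamma|<s$.
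- **(P)** $p\in\mathcal P(s,L)$. That is, the derivatives of $p$ up to order $\lceil s\rceil-1$ are bounded by $L$, those of top order are Hölder with exponent $s-\lceil s\rceil+1$ and constant $L$, and $p\ge1/L$ on $\mathbb D$.

For $s=2$, (K) allows a nonnegative symmetric kernel, and (P) amounts to bounded second derivatives. Below, $n$ is large and constants depend only on $d,s,L,K,\alpha$. The size of the standardized bias is measured by

$$\beta=\sqrt{nh^{2s+d}},\qquad\beta_M=\beta\,2^{(2-s)_+M}.$$

So $\beta\asymp1$ at the MSE-optimal bandwidth, and $\beta=\sqrt{\log n}$ at $h_*$. We also need the critical variance of the kernel,

$$\varsigma^2=\sup_{v\ne0}\frac{1-r(v)^2-\nabla r(v)^\top\Gamma^{-1}\nabla r(v)}{(1-|r(v)|)^2}\in[1,\infty).$$

**Lemma 1 (Poisson approximation with bias).** *Assume (K), (P), $h\ge n^{-1/(d+1)}$ and $\beta_M\le c_0\sqrt{\log n}$ for a small constant $c_0$. There is $t_0\asymp\sqrt{\log n}$ such that $\Lambda\ge0$ on $[t_0,\infty)$, $\Lambda(t_0)\ge\log n$, and*

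$$\sup_{t\ge t_0}|F_p(t)-e^{-\Lambda(t)}|\le C\Big(\frac{\log^7n}{nh^d}\Big)^{1/6}+C\beta2^{-sM}\sqrt{\log n}+e^{C(1+\beta_M)\sqrt{\log n}}\big(h^{1/2}+h^{d/\varsigma^2}\big).$$

Lemma 1 reduces calibration to the estimation of a functional. Our main result is that this functional is estimable.

**Theorem 2 (Estimating the law of the $L_\infty$ error).** *Assume (K). There are constants $c_0,C_0,C>0$ such that, if $h\ge n^{-1/(d+1)}$ and*

$$C_0\{(1+\beta)\sqrt{\log n}+M\}\le J\le c_0\log n,\qquad\beta_M\le c_0\sqrt{\log n},\tag{4}$$

*then*

$$\sup_{p\in\mathcal P(s,L)}E\|\hat F-F_p\|_\infty\le C\Delta_n,\qquad\Delta_n=e^{-c_0J}+\beta2^{-sM}\sqrt{\log n}.$$

Two cases are of particular interest.

- **(i)** Let $s\ge2$ and $n^{-1/(d+1)}\le h\le c_1h_*$ with $c_1$ small. Take $J=\lfloor c_0\log n\rfloor$ and $M=\lfloor J/(2C_0)\rfloor$. Then $\Delta_n\le n^{-c}$ for some $c>0$.
- **(ii)** Let $s>1$ and $h\asymp n^{-1/(2s+d)}$. The universal tuning of Section 3 satisfies (4) and gives $\Delta_n=O((\log n)^{-(s-1)/2})$.

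**Theorem 3 (Confidence bands).** *Under the conditions of Theorem 2, if $\Delta_n\to0$, then*

$$\sup_{p\in\mathcal P(s,L)}\Big|P\big(p(x)\in\hat C_{1-\alpha}(x)\ \forall x\in\mathbb D\big)-(1-\alpha)\Big|\le C\sqrt{\Delta_n}.$$

*Moreover, $\hat t_{1-\alpha}\le C\sqrt{\log n}$ with probability at least $1-C\sqrt{\Delta_n}$.*

At $h=c_1h_*$ the width has the minimax order $h_*^s$. Exact coverage alone could be produced by randomly spoiling a conservative band. Theorem 2 says more: the critical value tracks the true quantile for each $p$.

**Theorem 4 (Data-driven bandwidth).** *Assume (K) and (P). Suppose that $\hat h/h_n\to1$ in probability for some deterministic $h_n\asymp n^{-1/(2s+d)}$. Then the band of Section 3 has coverage $1-\alpha+o(1)$.*

For $s=2$, the hypothesis is the usual consistency property of the rule of thumb and of least-squares cross-validation (Hall, 1983; Stone, 1984). No rate is required.

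### 4.2 Optimality

Let $F_p^0$ be the distribution function of the centered statistic $\sqrt{nh^d}\|\hat p_h-p_h\|_{\mathbb D}$.

**Theorem 5 (Limits of calibration).** *Assume (K), and let $L$ be large enough. Infima over $\tilde F$ range over all estimators.*

*(a) There is a constant $C_2$ such that, if $C_2h_*\le h\le1$, then*

$$\liminf_n\ \inf_{\tilde F}\sup_{p\in\mathcal P(s,L)}E\|\tilde F-F_p\|_\infty\ge\tfrac12 .$$

*(b) If $h\to0$ and $\liminf\beta>0$, then at no point $x_0\in\mathbb D$ can the distribution function of $\sqrt{nh^d}|\hat p_h(x_0)-p(x_0)|$ be estimated consistently, uniformly over $\mathcal P(s,L)$.*

*(c) Let $s\ge2$ and $\beta\asymp1$. Let $t^*$ be any critical value with $F^0_p(t^*)\to1-\alpha$ in probability, uniformly over $\mathcal P(s,L)$. Then*

$$\inf_{p\in\mathcal P(s,L)}P\big(\sqrt{nh^d}\|\hat p_h-p\|_{\mathbb D}\le t^*\big)\to0 .$$

The risk $1/2$ in (a) is that of the constant estimator. So (a) and case (i) locate the threshold at $h\asymp h_*$. Part (b) shows that our positive result is a consequence of simultaneity.

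The hypothesis in (c) is what bootstrap consistency provides (Chernozhukov, Chetverikov and Kato, 2014, 2017). A debiased KDE is a KDE with another kernel. So for smooth compactly supported kernels, (c) with $s=2$ shows that bootstrapping it fails without extra smoothness.

Finally, we identify the best possible accuracy.

**Theorem 6 (Minimax rate of calibration).** *Let $d=1$, $s\ge2$, $h\asymp n^{-1/(2s+1)}$, and let $L$ be large enough. Assume (K), $K\in C^\infty$ and $\varsigma^2<(2s+1)/(s-1)$. Then*

$$\inf_{\tilde F}\sup_{p\in\mathcal P(s,L)}E\|\tilde F-F_p\|_\infty=n^{-(s-1)/(2s+1)^2+o(1)}.$$

A variant of (2) attains this rate. The factor $s-1$ appears because the intensity depends on the slope of the bias.

*Remark 2.* For $s=2$ the kernel condition is $\varsigma^2<5$. The Gaussian kernel has $\varsigma^2=2$; the upper bound reduces to $e^x-4e^{x/2}+3+x\ge0$ for $x\ge0$. Under smooth truncation far in the tails, the covariance converges with all its derivatives, so $\varsigma^2$ stays close to 2. Rescaled truncations therefore satisfy the assumptions.

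## 5 Discussion

The smoothing bias cannot be located, but its effect on the maximal deviation can be estimated. Several questions remain.

- **Finite samples.** Our results are asymptotic, and we have run no simulations. Theorem 6 shows that uniform calibration is necessarily slow: the rate is $n^{-1/25+o(1)}$ for $s=2$. When extra smoothness is credible, debiasing is simpler.
- **The threshold.** We do not know the critical constant between $c_1$ and $C_2$. For $1<s<2$, condition (4) stops short of $h_*$. We do not treat $s\le1$.
- **Other settings.** We assume a compactly supported kernel and a density that is positive on $\mathbb D$. We expect the method to extend to local polynomial regression, but have not proved this.

## Appendix A: Proofs of the Upper Bounds

Write $\lambda=\log n$ and $N=h^{-d}$. Under the conditions of Lemma 1, $\log N\asymp\lambda$ and $nh^d\ge1/h$.

### A.1 Preliminaries

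We use the Borell–TIS inequality and the following results.

**(F1)** (Chernozhukov, Chetverikov and Kato, 2017, Proposition 2.1.) Consider $n$ IID centered vectors in $\mathbb R^\ell$ whose coordinates have variances in $[c,C]$ and are bounded by $B\ge1$. On rectangles, the law of their normalized sum is within $C(B^2\log^7(\ell n)/n)^{1/6}$ of the matching Gaussian law.

**(F2)** (Lemma A.1 of the same paper; Chernozhukov et al., 2022, Proposition 2.1.) Consider a centered Gaussian vector in $\mathbb R^\ell$ with variances at least $c$. Moving the faces of a rectangle by at most $a$ changes its probability by at most $Ca\sqrt{\log\ell}$. Changing the covariances by at most $a$ changes it by at most $C\sqrt a\log\ell$.

**(F3)** (Kac–Rice; Azaïs and Wschebor, 2009, Theorems 6.2 and 6.4, Proposition 6.5.) Let $Z:\mathbb R^d\to\mathbb R^d$ be Gaussian, with $C^2$ paths and nondegenerate marginals. Its zeros are almost surely nondegenerate, and

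$$E\sum_{y\in Q:Z(y)=0}1_{O_y}=\int_QE\big[|\det\nabla Z(y)|\,1_{O_y}\mid Z(y)=0\big]\,p_{Z(y)}(0)\,dy.$$

Here $O_y$ is the event that a continuous field indexed by $y$, jointly Gaussian with $Z$, lies in a given open set.

**(F4)** (Arratia, Goldstein and Gordon, 1989, Theorem 1.) Suppose that each indicator $I_i$ is independent of the family of indicators outside a neighborhood $\mathcal N_i\ni i$. Then

$$\Big|P\Big(\sum_iI_i=0\Big)-e^{-\sum_iEI_i}\Big|\le\sum_i\sum_{j\in\mathcal N_i}EI_i\,EI_j+\sum_i\sum_{j\in\mathcal N_i\setminus\{i\}}EI_iI_j.$$

**Bounds on the bias.** The function $2^{-d}K(\cdot/2)-K$ and its derivatives annihilate polynomials of degree less than $s$. By Taylor's theorem and a change of variables, the entries of $\xi_m$ and $\chi_m$ of derivative order $j\in\{0,1,2\}$ satisfy

$$|\xi_m^{(j)}|\le C\beta2^{(j-s)m},\qquad E|\chi_m^{(j)}(y,X_1)|^2\le Cn2^{(d+2j)m}.\tag{5}$$

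Summing over $m$ gives

$$|b-\bar b|\le C\beta2^{-sM},\qquad|\bar b|+|\nabla\bar b|\le C\beta,\qquad|\nabla^2\bar b|\le C\beta_M.\tag{6}$$

When $s=2$, the last bound follows instead from $\nabla^2\bar b(y)=\sqrt{nh^d}\,h^2\{(K_h-K_{2^{-M}h})*\nabla^2p\}(hy)$.

**Bounds on the noise.** On $T$ we have $c\le\sigma\le C$ and $|\nabla\sigma|+|\nabla^2\sigma|\le Ch$. The field $Z_n(y)=\sqrt{nh^d}(\hat p_h-p_h)(hy)$ is $Cn$-Lipschitz. Bernstein's inequality on a grid of mesh $n^{-3}$ gives, whenever $nh^d\ge\lambda$,

$$P(\|Z_n\|_T>C\sqrt\lambda)\le1/n.\tag{7}$$

**Bounds on the intensity.** By (1), for real arguments with $a\ge C(1+|H|)$,

$$\psi(a,v,H)\asymp a^{d-1}\phi(a)\varphi(v).\tag{8}$$

Now let $t\ge1$. Suppose that the value and gradient entries of $\zeta\in\mathbb C^q$ have modulus at most $R\le t$, and its Hessian entries have modulus at most $R'$. Then (1) gives, uniformly for $\sigma$ in compact subsets of $(0,\infty)$,

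$$(|\Psi_{t,\sigma}|+|\partial_t\Psi_{t,\sigma}|+|\partial_\sigma\Psi_{t,\sigma}|)(\zeta)\le C(t+R')^{d+2}e^{-t^2/(2\sigma^2)+CtR}.\tag{9}$$

By Cauchy's inequality, the same bound holds for $|c_\gamma|+|\partial_tc_\gamma|+|\partial_\sigma c_\gamma|$ multiplied by the $\gamma$-th power of these radii.

### A.2 Proof of Lemma 1

**Lemma 7 (Gaussian approximation).** *Under the conditions of Lemma 1,*

$$\sup_t\big|F_p(t)-P(\|\sigma W+\bar b\|_T\le t)\big|\le C\big\{(\lambda^7/(nh^d))^{1/6}+\lambda h^{1/2}+\beta2^{-sM}\sqrt\lambda\big\}.$$

*Proof.* Take a grid of mesh $n^{-3}$ in $T$. Replacing $b$ by $\bar b$ and $T$ by the grid changes $\|Z_n+b\|_T$ by at most $C(\beta2^{-sM}+1/n)$. By stationarity and Markov's inequality, $\|\nabla(\sigma W)\|_T\le n^2$ with probability at least $1-C/n$. So discretization changes $\|\sigma W+\bar b\|_T$ by at most $C/n$ with that probability.

On the grid, the events in question are rectangles. Apply (F1) with $B=Ch^{-d/2}$. Since $p$ is Lipschitz,

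$$\mathrm{Cov}(Z_n(y),Z_n(y'))=\int K(y-v)K(y'-v)p(hv)\,dv+O(h^d)=\sigma(y)\sigma(y')r(y-y')+O(h).$$

The two parts of (F2) finish the proof. ∎

**Lemma 8 (Crossing a curved barrier).** *Let $g_\pm$ be $C^4$ near $T$. Suppose that $g_\pm\ge u$ and $|\nabla g_\pm|+|\nabla^2g_\pm|\le\delta$ on $T$, where $u\ge C(1+\delta)$ for a large constant $C$. Put $\Lambda_g=\sum_\pm\int_T\psi(\mathcal Dg_\pm)$. Then*

$$\big|P(-g_-\le W\le g_+\text{ on }T)-e^{-\Lambda_g}\big|\le Ne^{-u^2/2+Cu(1+\delta)}\big\{e^{-u^2/(2\varsigma^2)}+h\big\}.$$

*Proof.* By (K), $W$ has $C^3$ paths. A *peak* of sign $\pm$ is a point of $T$ at which $\pm W-g_\pm$ is positive and has zero gradient. Let $R_d=3\sqrt d$ and

$$\tilde W_y(v)=W(y+v)-r(v)W(y)+\nabla r(v)^\top\Gamma^{-1}\nabla W(y),\qquad S_y=\sup_{0<|v|\le R_d}\frac{|\tilde W_y(v)|}{1-|r(v)|}.$$

The three objects $\tilde W_y$, $W(y)$ and $\nabla W(y)$ are independent. The field $\tilde W_y$ vanishes with its gradient at $v=0$. Also $1-|r(v)|\asymp|v|^2$ for $|v|\le R_d$, because a compactly supported $K$ cannot equal plus or minus a translate of itself. It follows that $ES_y\le C$, and Borell–TIS applies to $S_y$ with variance $\varsigma^2$. Moreover, $\nabla^2W(y)=\nabla^2\tilde W_y(0)-W(y)\Gamma$ and $|\nabla^2\tilde W_y(0)|\le CS_y$.

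*Regular peaks.* Call a peak $y$ *regular* if $S_y\le u-C_3\delta$, where $C_3$ is a large constant. By symmetry consider the sign $+$, and let $w=W(y)>u$. Take $y+v\in T$ with $0<|v|\le R_d$. Using $\nabla W(y)=\nabla g_+(y)$ and $-\nabla r(v)=\Gamma v+O(|v|^2)$,

$$(W-g_+)(y+v)-(W-g_+)(y)\le-(1-r)w+(1-|r|)S_y+C\delta|v|^2\le-c(w-u)|v|^2 .$$

So $y$ is a strict maximizer of $W-g_+$ within distance $R_d$. Its Hessian is negative definite, as almost surely no peak lies on $\partial T$.

Next, $-W(y+v)\le-rw+(1-|r|)S_y+C\delta|v|$. If $r(v)\ge0$, this is at most $S_y+C\delta<w$. If $r(v)<0$, then $|v|\ge c$, and it is at most $|r|w+(1-|r|)(S_y+C\delta)<w$. Applying these inequalities at both points shows that no two regular peaks, of the same or opposite signs, lie within distance $R_d$.

*Irregular peaks.* Partition $T$ into $O(N)$ equal cubes $Q_i$ of side in $[\frac12,1]$. Let $Y_i$ count the irregular peaks in $Q_i$. By (F3), independence and Borell–TIS,

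$$EY_i\le CE\big[(\delta+W(0)+S_0)^d\,1\{W(0)>u,\ S_0>u-C_3\delta\}\big]\le e^{-u^2/2-u^2/(2\varsigma^2)+Cu(1+\delta)}=:\pi_* .$$

*Poisson approximation.* Let $I_i$ indicate that $Q_i$ contains a peak. Count each peak with the sign of $\det(-\nabla^2(\pm W-g_\pm))$. By (F3), the signed count in $Q_i$ has mean $\sum_\pm\int_{Q_i}\psi(\mathcal Dg_\pm)$. It equals $I_i$ if $Y_i=0$, and always differs from $I_i$ by at most $3Y_i$. Hence $|\sum_iEI_i-\Lambda_g|\le CN\pi_*$. Also $\Lambda_g\ge0$ by (8).

Call two cubes neighbors if their $\ell_\infty$ distance is at most one. The indicator $I_i$ is independent of the family of its non-neighbors. For distinct neighbors, $I_iI_j\le Y_i+Y_j$. Borell–TIS gives $EI_i\le e^{-u^2/2+Cu}$, and $\varsigma\ge1$. So (F4) yields

$$\Big|P\Big(\sum_iI_i=0\Big)-e^{-\Lambda_g}\Big|\le CN\pi_*.$$

Finally, every peak is a crossing of a barrier, and a crossing without a peak forces $\|W\|_{\partial T}>u$. The latter has probability at most $CNh\,e^{-u^2/2+Cu}$. ∎

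*Proof of Lemma 1.* Let $A=C_1(1+\beta)\sqrt\lambda$ and $\bar\sigma=\max_T\sigma$. We take $C_1$ large and then $c_0$ small. Define $t_0$ by

$$\int_Te^{-t_0^2/(2\sigma^2(y))}dy=e^A.\tag{10}$$

This is possible because $A\le\frac12\log N$, and it gives $t_0^2\le2\bar\sigma^2\log N$. On a subcube of side $1/(h\lambda)$ we have $\sigma\ge\bar\sigma-C/\lambda$. Therefore

$$e^A\le Ne^{-t_0^2/(2\bar\sigma^2)}\le C\lambda^de^A,\tag{11}$$

and $t_0\asymp\sqrt\lambda$ with constants free of $C_1$. By (6), (8) and (10), $\Lambda\ge0$ on $[t_0,\infty)$ and $\Lambda(t_0)\ge ce^{A-C\beta\sqrt\lambda}\ge\lambda$.

For $t\ge t_0$, apply Lemma 8 with

$$g_\pm=(t\mp\bar b)/\sigma,\qquad u=(t-\|\bar b\|_T)/\bar\sigma,\qquad\delta=C(\beta_M+ht).$$

The vectors $\mathcal Dg_\pm$ and $(te_0\mp\xi)/\sigma$ have the same first entry and differ by $O(ht)$ in the others. So (1) gives $|\Lambda_g-\Lambda(t)|\le Cht^{d+1}Ne^{-u^2/2}$.

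This bound and that of Lemma 8 decrease in $t\ge t_0$. By (11), their sum is at most $e^{C(1+\beta_M)\sqrt\lambda}(h^{d/\varsigma^2}+h)$. Now add the error from Lemma 7. ∎

### A.3 Proof of Theorem 2

Let $\tilde\Lambda$ be $\hat\Lambda$ with $\sigma$ in place of $\hat\sigma$. We use repeatedly that, when $R/\sqrt\lambda$ is small, the logarithmic derivative in $t$ of the right side of (9) is at most $-1$ on $[t_0,\infty)$. Its supremum and its integral over that range are therefore bounded by its value at $t_0$.

**Step 1: Truncation.** Fix $1<\tau<\min(2,2^{s-1})$, and let $\bar\xi_j=\sup_y\sum_{m\le M}\tau^m|\xi_{m,j}(y)|$. By (5), the value and gradient entries of $\bar\xi$ are at most $C\beta$. Its Hessian entries are at most $C\beta4^M$.

Expand $\xi^\gamma=\sum_{m_1,\dots,m_k}\prod_l\xi_{m_l,j_l}$. The terms absent from $EU_\gamma$ are exactly those with $\sum_lm_l>J$. This includes all terms when $|\gamma|>J$, in which case we set $U_\gamma=0$. Thus

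$$|\xi^\gamma-EU_\gamma|\le\tau^{-J}\bar\xi^\gamma.$$

Cauchy's inequality at radii $2\bar\xi_j$ gives

$$\sum_\gamma|c_\gamma|\bar\xi^\gamma\le C(t4^M)^{d+2}e^{-t^2/(2\sigma^2)+Ct\beta}.$$

Integrate over $T$ and use (10). For $C_0$ large, (4) gives

$$\sup_{t\ge t_0}|E\tilde\Lambda-\Lambda|\le\tau^{-J}e^{C(A+M)}\le\tau^{-J/2}.\tag{12}$$

**Step 2: Second moments.** Let $f_1,\dots,f_k$ satisfy $|Ef_l(X_1)|\le B_l\beta$ and $Ef_l(X_1)^2\le nB_l^2$, where $k\le n/2$. Let $U$ be the U-statistic with kernel $\prod_lf_l(x_l)$.

To compute $EU^2$, draw two independent uniform $k$-tuples of distinct indices. There are $\binom kj^2j!$ patterns in which exactly $j$ indices coincide. Each has probability at most $1/(n)_j\le(2/n)^j$. Given such a pattern, Cauchy–Schwarz bounds the expected product by $n^j\beta^{2(k-j)}\prod_lB_l^2$. Hence

$$EU^2\le\prod_lB_l^2\sum_j\binom kj(2k)^j\beta^{2(k-j)}=(\beta^2+2k)^k\prod_lB_l^2.\tag{13}$$

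By (5), we may take $B_l=C2^{(d/2+2)m_l}$. At most $\binom Jk\le2^J$ tuples $(m_l)$ enter $U_\gamma$. Thus

$$\|U_\gamma(y)\|_2\le C^JR^{|\gamma|},\qquad R:=(\beta^2+2J)^{1/2}\le C\sqrt J.\tag{14}$$

**Step 3: Averaging over locations.** If $|y-y'|_\infty>1$, then $\chi_m(y,\cdot)$ and $\chi_{m'}(y',\cdot)$ have disjoint supports. Overlapping index tuples then contribute zero to $EU_\gamma(y)U_\gamma(y')$. Two random tuples overlap with probability at most $k^2/n$, so

$$|\mathrm{Cov}(U_\gamma(y),U_\gamma(y'))|\le(k^2/n)\,|EU_\gamma(y)\,EU_\gamma(y')|.$$

Since $NJ^2/n\le1$, every bounded function $f$ satisfies

$$\mathrm{Var}\int_TfU_\gamma\le CN\|f\|_\infty^2\sup_y\|U_\gamma(y)\|_2^2.$$

Take $f=\partial_tc_\gamma(t,\sigma(\cdot))$ and apply (9) with all radii equal to $R$. There are at most $(J+1)^q$ indices $\gamma$. By (11), (14) and $A\le J\le\sqrt{\lambda J}$,

$$E\sup_{t\ge t_0}|\tilde\Lambda-E\tilde\Lambda|\le\sum_\gamma\int_{t_0}^\infty\Big(\mathrm{Var}\int_T\partial_tc_\gamma\,U_\gamma\Big)^{1/2}dt\le N^{-1/2}e^{C\sqrt{\lambda J}}.\tag{15}$$

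**Step 4: Estimating $\sigma$.** By (7), outside an event of probability $1/n$ we have $\|\hat\sigma-\sigma\|_T\le\epsilon_n:=C\sqrt{\lambda/(nh^d)}$. Then

$$\sup_{t\ge t_0}|\hat\Lambda-\tilde\Lambda|\le\epsilon_n\sum_\gamma\ \sup_{t\ge t_0,\ c\le\sigma'\le\bar\sigma+\epsilon_n}|\partial_\sigma c_\gamma(t,\sigma')|\int_T|U_\gamma|.$$

Since $\lambda\epsilon_n\to0$, the bounds (9), (11) and (14) show that the right side has mean at most

$$(nh^d)^{-1/2}e^{C\sqrt{\lambda J}}.\tag{16}$$

**Step 5: Conclusion.** For small $c_0$, the bounds (15) and (16), and the first and third terms in Lemma 1, are all at most $n^{-c}\le e^{-c_0J}$. So is (12).

We have $\Lambda\ge0$ on $[t_0,\infty)$, and $F_p$ is nondecreasing. Hence

$$\sup_{t\ge t_0}|\hat F-F_p|\le C\sup_{t\ge t_0}|\hat\Lambda-\Lambda|+C\Delta_n.$$

For $t<t_0$, both functions are bounded by their values at $t_0$, and $F_p(t_0)\le1/n+C\Delta_n$. Taking expectations proves the theorem. ∎

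### A.4 Proofs of Theorems 3 and 4

*Theorem 3.* For some sample, $F_p$ is within $C\Delta_n$ of the continuous function $\hat F$. So its jumps are $O(\Delta_n)$. Choose deterministic $t_\pm$ with $F_p(t_\pm)=1-\alpha\pm2\sqrt{\Delta_n}+O(\Delta_n)$.

By Markov's inequality, $\|\hat F-F_p\|_\infty\le\sqrt{\Delta_n}$ with probability at least $1-C\sqrt{\Delta_n}$. On that event $t_-\le\hat t_{1-\alpha}\le t_+$, which gives the coverage bound. By (6) and (7), $t_+\le C\sqrt\lambda$. ∎

*Theorem 4.* Let $\tilde h_n$ be the rounding of $h_n$ with the same $V$. Then

$$P(\tilde h\ne\tilde h_n)=E\min\{1,\varepsilon^{-1}|\log(\hat h/h_n)|\}\to0.$$

Given $V$, the bandwidth $\tilde h_n\asymp n^{-1/(2s+d)}$ is deterministic. Theorem 3 applies to it in case (ii). ∎

## Appendix B: Proof of Theorem 5

Fix a smooth density $p_0\in\mathcal P(s,L/2)$ that equals a constant $a_0$ on $[-1,2]^d$. Its bias vanishes on $\mathbb D$. Let $\omega$ be smooth and supported in $(-\frac12,\frac12)^d$, with $\omega(0)=1$ and $\int\omega=0$. Throughout, $\varepsilon>0$ is small enough that the perturbed densities belong to $\mathcal P(s,L)$.

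**(a)** Let $p_j=p_0+\varepsilon h_*^s\,\omega((\cdot-x_j)/h_*)$ for $\ell\asymp h_*^{-d}$ points $x_j\in\mathbb D$, with disjoint bumps. The $\chi^2$ divergence of $\ell^{-1}\sum_jP_j^n$ from $P_0^n$ is at most

$$\ell^{-1}\exp(C\varepsilon^2nh_*^{2s+d})=\ell^{-1}n^{C\varepsilon^2}\to0.$$

By (7), the stochastic error is at most $Ch_*^s(h_*/h)^{d/2}$ with probability at least $1-1/n$. Under $p_j$, the bias at $x_j$ has size at least $\varepsilon h_*^s\{1-C(h_*/h)^d\}$.

Take $C_2$ large and $t=\varepsilon h_*^s\sqrt{nh^d}/2$. Then $F_{p_0}(t)\ge1-1/n$, while $F_{p_j}(t)\le1/n$ for every $j\ge1$. Le Cam's lemma gives the claim.

**(b)** Let $p_1=p_0+\varepsilon\eta^s\omega((\cdot-x_0)/\eta)$ with $\eta=c\,n^{-1/(2s+d)}$ and $c$ small. The total variation distance between $P_0^n$ and $P_1^n$ is at most $1/2$.

Under both densities, the standardized noise at $x_0$ tends to $N(0,a_0\|K\|_2^2)$. The standardized bias is zero under $p_0$. Under $p_1$ its size is at least $\varepsilon\eta^s\sqrt{nh^d}/2$, which is bounded away from zero. The two target distributions therefore stay apart, and Le Cam's lemma applies.

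**(c)** For $s\ge2$ and smooth $p$, we may let $M\to\infty$ in Lemma 1. This replaces $\xi$ by $\mathcal Db$ and removes the term $\beta2^{-sM}\sqrt\lambda$. The same proof with $b=0$ approximates $F_p^0$ by $e^{-\Lambda^0}$, where $\Lambda^0(t)=\int_T\Psi_{t,\sigma}(0)$.

Choose $v_0$ with $\int K(x)e^{-iv_0^\top x}dx\ne1$. Let $\vartheta$ be a smooth cutoff that is symmetric about the center $x_c$ of $\mathbb D$, equals one on $[-\frac12,\frac32]^d$, and is supported in $[-1,2]^d$. Take

$$p(x)=p_0(x)+\varepsilon h^s\vartheta(x)\sin\big(v_0^\top(x-x_c)/h\big).$$

Then $b$ is a sinusoid with amplitude of order one. So $\mathcal Db$ is bounded, and $|b|\ge c$ on a fixed fraction of $T$. Also $\sigma$ is constant up to $O(h^s)$.

Choose $t_1\ge t_0$ with $e^{-\Lambda^0(t_1)}=1-\alpha/2$, so that $t_1\asymp\sqrt\lambda$. By hypothesis, $P(t^*\le t_1)\to1$. By (8), $\Lambda(t_1)\ge ce^{ct_1}\Lambda^0(t_1)\to\infty$. Hence $F_p(t_1)\to0$. ∎

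## Appendix C: Proof of Theorem 6

Put $\nu=(s-1)/(2s+1)$, so that the claimed rate is $h^{\nu+o(1)}$.

Let $\mu(v)=\frac12E|W'(0)-v|$. This function is even and entire, with $\mu''=\varphi$ and $\mu(v)=\Gamma\varphi(v)+v\mu'(v)$. For $d=1$,

$$\psi(\mathcal Dg)=\varphi(g')\{\Gamma\phi(g)+g''\bar\Phi(g)\}=\phi(g)\mu(g')+\{\mu'(g')\bar\Phi(g)\}'.$$

The last term integrates to $O(e^{-u^2/2})$. So Lemma 1 remains true when $\psi(a,v,H)$ is replaced by $\phi(a)\mu(v)$, and so does (9). We make this replacement from now on. Hessian entries disappear, and

$$\Psi_{t,\sigma}(\zeta_0,\zeta_1)=2\phi(t/\sigma)\,\mu(\zeta_1/\sigma)\cosh(t\zeta_0/\sigma^2)\,e^{-\zeta_0^2/(2\sigma^2)}.\tag{17}$$

Since $\beta\asymp1$ and $(nh)^{-1/6}=O(h^{2/3})$, the error in Lemma 1 is at most

$$C2^{-sM}\sqrt\lambda+h^{\min(1/2,\,\varsigma^{-2})-o(1)}.\tag{18}$$

By assumption, $\min(1/2,\varsigma^{-2})>\nu$.

**Upper bound.** Take $M=J$ with $2^J\asymp h^{-1/(2s+1)}$. In (2), keep only the indices with $|\gamma|\le k_0:=\lceil\lambda/\sqrt{\log\lambda}\rceil$. We follow Appendix A.3.

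The discarded degrees contribute at most $(C/\sqrt{k_0})^{k_0}e^{C\sqrt{\lambda k_0}}$, by Cauchy's inequality at radius $\sqrt{k_0}$. This is smaller than every power of $h$.

Step 1 now works for every fixed $1<\tau<2^{s-1}$ and gives $\tau^{-J}e^{O(\sqrt\lambda)}$. Letting $\tau\uparrow2^{s-1}$, the truncation error is $h^{\nu-o(1)}$.

In (13), we may take $B_l=C2^{3m_l/2}$. Since $\binom Jk=n^{o(1)}$ for $k\le k_0$, the bound (14) becomes

$$\|U_\gamma\|_2\le n^{o(1)}2^{3J/2}R^{|\gamma|},\qquad R=C\sqrt{k_0}=o(\sqrt\lambda).$$

Steps 3 and 4 therefore give an error of at most $n^{o(1)}2^{3J/2}\{h^{1/2}+(nh)^{-1/2}\}=h^{\nu-o(1)}$. Step 5 and (18) complete the upper bound.

**Lower bound.** Fix an even $k$ so large that

$$\nu_k:=\frac{k(s-1)}{k(2s+1)-1}<\min(1/2,\varsigma^{-2}).$$

Note that $\nu_k\downarrow\nu$ as $k\to\infty$. Let $\pi_0,\pi_1$ be the equal mixtures of a point mass at zero with the densities $(1\pm P_k)/2$ on $[-1,1]$, where $P_k$ is the Legendre polynomial. Their moments agree below order $k$ and differ at order $k$.

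Split $[0,1]$ into $\ell$ cells of length $\eta=1/\ell=\rho h$, where $\rho^{k(2s+1)-1}\asymp h/\lambda$. Choose a fixed $k'$ with $\rho^{k'}\le h^2$. Now let $\omega\ne0$ be smooth and supported in $(0,1)$, with vanishing moments of orders $0,\dots,k'$. With $p_0$ as in Appendix B, define

$$p_\theta=p_0+f_\theta,\qquad f_\theta(x)=\varepsilon\eta^s\sum_{i=1}^\ell\theta_i\,\omega(x/\eta-i+1),$$

where the $\theta_i$ are IID from $\pi_0$ or from $\pi_1$.

*The mixtures are indistinguishable.* The cell counts $n_i$ have the same law for every $\theta$. Given the counts, the cells are independent under either prior. Let $\mathcal L_0,\mathcal L_1$ be the two mixture densities in cell $i$, relative to uniform points. Both are at least $1/2$, because of the mass at zero. Expanding the likelihood in powers of $\theta_i$,

$$\int(\sqrt{\mathcal L_0}-\sqrt{\mathcal L_1})^2\le\int(\mathcal L_0-\mathcal L_1)^2\le\sum_{j\ge k}\binom{n_i}j(C\eta^{2s})^j .$$

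Since $E\binom{n_i}j\le(na_0\eta)^j/j!$, the total squared Hellinger distance is at most

$$C\ell(n\eta^{2s+1})^k\asymp h^{-1}\rho^{k(2s+1)-1}\to0.$$

*The targets are separated.* Expand the smooth kernel against the vanishing moments of $\omega$. This shows that $y\mapsto\sqrt{nh}\,(K_h*f_\theta)(hy)$ has $C^1$ norm $O(\rho^{k'})=O(h^2)$. Therefore $b(y)=-\sqrt{nh}f_\theta(hy)+O(h^2)$ in $C^1$, and $\sigma=\sigma_0+O(h^2)$ with $\sigma_0^2=a_0\|K\|_2^2$.

Define $t_1$ by $\phi(t_1/\sigma_0)=h$. Then $t_1\ge t_0$ by (11). Let $M\to\infty$ as in Appendix B, and put $\kappa=\varepsilon\beta\rho^{s-1}/\sigma_0$. By (17),

$$\Lambda(t_1)=\frac2\ell\sum_{i=1}^\ell G_n(\kappa\theta_i)+O(h),$$

where

$$G_n(z)=\int_0^1\mu(z\omega')\cosh(z\rho\omega t_1/\sigma_0)\,e^{-z^2\rho^2\omega^2/2}\,dx .$$

Since $\rho t_1\to0$, the functions $G_n$ converge to $\int_0^1\mu(z\omega')dx$ locally uniformly on $\mathbb C$. The $k$-th Taylor coefficient of the limit is $\varphi^{(k-2)}(0)\int(\omega')^k/k!$, which is nonzero because $k$ is even. So the two prior means of $\Lambda(t_1)$ differ by an amount of order $\kappa^k=h^{\nu_k+o(1)}$, and both tend to $2\mu(0)$.

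Under each prior, $\Lambda(t_1)$ lies within $O_P(h^{1/2})$ of its mean. By (18), $F_{p_\theta}(t_1)$ therefore concentrates within $o_P(\kappa^k)$ of one of two numbers whose distance has order $\kappa^k$. As the mixtures are indistinguishable, the minimax risk is at least $c\kappa^k$. Letting $k\to\infty$ proves the theorem. ∎
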